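\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\pa}{\partial}
\newcommand{\pav}{\partial_{\mathbf v}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lesa}{\lesssim}
\newcommand{\av}{\mathrm{av}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\og}{\mathring g}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

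\begin{document}

\title[A sharp stability criterion for Einstein--de Sitter universes]
{A sharp criterion for the nonlinear stability of Einstein--de Sitter universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernhardt, Fajman and Wyatt proved that Einstein--de Sitter universes on $\TT^3$ are future stable under the Einstein--Euler equations when the fluid is a polytrope of index $n>3$. We consider general equations of state $p(\rho)$ whose sound speed tends to zero at low density, regularly and slowly enough to suppress the Jeans instability. In this class we show that the flat FLRW solutions are future stable if and only if $\int_0 p'(\rho)^{1/4}\,d\rho/\rho<\infty$. When the integral converges, small perturbations of any expanding homogeneous solution, without symmetry, are future complete and converge to an Einstein--de Sitter universe, and we obtain the optimal decay rate for the fluid. When it diverges, there are arbitrarily small perturbations which form shocks, and we determine the order of their lifespan.
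\end{abstract}

\maketitle

\section{Introduction}
The matter-dominated epoch of the universe is usually described by a spatially flat FLRW spacetime
\begin{equation}\label{flrw}
\mc M=(t_0,\infty)\times\TT^3,\qquad \bar g=-dt^2+a(t)^2\delta_{ij}dx^idx^j,
\end{equation}
filled with a fluid whose pressure becomes negligible at late times. Here $\TT^3$ is the quotient of $\RR^3$ by any lattice. The field equations are the Einstein--Euler equations without cosmological constant,
\begin{equation}\label{EE}
R_{\mu\nu}[\bar g]-\tfrac12R[\bar g]\bar g_{\mu\nu}=(\rho+p)u_\mu u_\nu+p\,\bar g_{\mu\nu},\qquad \bar g(u,u)=-1,\qquad p=p(\rho).
\end{equation}
For $p=0$ the solution \eqref{flrw} is the Einstein--de Sitter (EdS) universe, with $a=t^{2/3}$, and it is linearly unstable. Bernhardt, Fajman and Wyatt \cite{BFW} showed that a polytropic pressure $p=C\rho^{1+1/n}$ with $n>3$ makes \eqref{flrw} nonlinearly stable while preserving the EdS asymptotics.

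Pressure has two competing effects. It opposes gravitational collapse, which is the reason for the condition $n>3$. It also sustains sound waves, and these may steepen into shocks. For polytropes the second effect is harmless. In this paper we find exactly where it takes over.

\begin{definition}[Admissible equations of state]\label{def:adm}
A function $p\in C^\infty(0,\rho_{\max})$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $0<p'<1$, and $p,p'\to0$ as $\rho\to0$;
\item[(A2)] $\chi:=\rho p''/p'$ satisfies $\limsup_{\rho\to0}|\chi|<\frac23$, and each $(\rho\pa_\rho)^k\chi$ is bounded near $\rho=0$;
\item[(A3)] $\int_0\rho^{1/6}p'(\rho)^{-1/2}\,d\rho/\rho<\infty$.
\end{enumerate}
\end{definition}

Here $\int_0$ is the integral over a neighbourhood of $\rho=0$. Condition (A1) says that the fluid is asymptotically dust, and (A2) limits how fast the sound speed varies. Condition (A3) makes the Jeans length outgrow the torus; for a polytrope it is the condition $n>3$. Throughout, initial data are smooth, satisfy the constraints, and have $0<\rho<\rho_{\max}$. We write $\rho_*$ and $c_*=p'(\rho_*)^{1/2}$ for the density and sound speed of the expanding solution \eqref{flrw}.

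\begin{theorem}[Main Theorem]\label{thm:main}
Let $p$ be admissible. The flat FLRW solutions of \eqref{EE} on $\TT^3$ are future nonlinearly stable if and only if
\begin{equation}\label{crit}
\int_0 p'(\rho)^{1/4}\,\frac{d\rho}{\rho}<\infty.
\end{equation}
More precisely:
\begin{enumerate}
\item[(i)] Suppose that \eqref{crit} holds. Then $t^{-2/3}a$ has a positive limit and $t^2\rho_*\to\frac43$. Fix any expanding, translation-invariant initial data set on $\TT^3$, isotropic or not. All data sufficiently close to it, in a Sobolev norm of fixed finite order, have future causally geodesically complete developments. At late times there are coordinates in which
\[
\bar g=-N^2dt^2+g_{ij}(a\,dx^i+X^idt)(a\,dx^j+X^jdt)
\]
and, for a constant positive definite matrix $g_\infty$,
\begin{subequations}\label{rates}
\begin{align}
\|N-1\|_{C^1}+\|X\|_{C^1}+\|g-g_\infty\|_{C^1}&=O(t^{-2/3}),\\
c_*^{1/2}\|\rho/\rho_*-1\|_{C^1}+c_*^{-1/2}\|v\|_{C^1}&=O(t^{-1/3}),\label{rates2}
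\end{align}
\end{subequations}
where $v_i=u_i/a$. For some arbitrarily small perturbations of FLRW, the left hand side of \eqref{rates2} is also bounded below by a positive multiple of $t^{-1/3}$ at late times.
\item[(ii)] Suppose that \eqref{crit} fails. Then the FLRW data are the $C^\infty$ limit of data whose developments form a shock: within finite proper time, first derivatives of the fluid variables become unbounded while the variables themselves stay bounded. These developments are future timelike geodesically incomplete.
\end{enumerate}
\end{theorem}

The quantitative statements are Theorems~\ref{thm:stab} and~\ref{thm:shock}.

\begin{remark}[Polytropes]
For $p=C\rho^{1+1/n}$ with $n>3$, and in conformal time $\tau\sim t^{1/3}$, the density contrast decays like $\tau^{-1+\frac3{2n}}$ and the velocity like $\tau^{-1-\frac3{2n}}$. These rates were observed numerically in \cite{FM}. In \cite{BFW} they are proved as upper bounds, with the loss of a small power of $\tau$. Part (i) also covers adiabatic gases with exponent in $(1,\frac43)$, and laws such as $p'=\rho^{1/3}|\log\rho|^q$ with $q>2$, which are closer to $n=3$ than any polytrope with $n>3$.
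\end{remark}

\begin{remark}[The threshold and the lifespan]
The laws $p'=|\log\rho|^{-q}$, $q>0$, are admissible, and they are stable exactly when $q>4$. For $1<q\le4$ the quantity $t^{-2/3}a$ still has a positive limit, so these are asymptotically EdS universes which are unstable. The perturbations of size $\ve$ in Theorem~\ref{thm:shock} break down at a time $t$ with $\log t\sim\ve^{-4/(4-q)}$ if $q<4$, and $\log\log t\sim\ve^{-1}$ if $q=4$. Theorem~\ref{thm:stab} gives a lower bound of the same order without symmetry.
\end{remark}

\begin{remark}[Scope]
We make no claim about $n\le3$, which is excluded by (A3), or about $p=K\rho$, which is excluded by (A1). For data of constant mean curvature we require smallness at the same Sobolev order as \cite{BFW}. Reducing general data to this case costs finitely many derivatives, which we do not count.
\end{remark}

\subsection{Earlier work on fluids in expanding spacetimes}
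\subsubsection{Accelerated expansion}
The stabilising effect of expansion on fluids was discovered in \cite{BRR}. With a positive cosmological constant, stability of FLRW solutions is known for sub-radiative linear equations of state \cite{RS13,Sp,Ol} and for classes of nonlinear ones \cite{LW}.

\subsubsection{Fixed decelerated backgrounds}
For $p=K\rho$ with $0<K<\frac13$ on a prescribed background $a=t^\alpha$, homogeneous fluids are stable if $K<1-\frac2{3\alpha}$ \cite{FOOW}. Ofner and Oliynyk \cite{OO} recently proved shock formation, with lifespan estimates, in the complementary range.

\subsubsection{The coupled system}
Allen and Rendall \cite{AR} studied linearised scalar perturbations and found a bifurcation at $n=3$. Rendall and St\aa hl \cite{RSt} proved breakdown of plane-symmetric solutions with large initial gradients. Numerical work indicates instability for linear equations of state \cite{Ma} and stability for polytropes with $n>3$ \cite{FM}. The latter was proved in \cite{BFW}, using a sourced wave gauge which builds on \cite{Be}. That theorem is the closest result to ours.

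\subsection{Main difficulties and outline of the proof}
By the classical WKB approximation (see for instance \cite{Mu}), sound waves on an asymptotically EdS background have velocity amplitude $A\sim c_*^{1/2}/\tau$. They have time to steepen if $\int^\infty A\,d\tau=\infty$, which suggests \eqref{crit}. A proof must recover the rate $A$ exactly, since \eqref{crit} may hold with an arbitrarily small margin. In \cite{BFW} the lost power of $\tau$ is compensated by the power decay of the sound speed, and this is no longer available.

\subsubsection{The gauge}
We use the constant mean curvature, spatially harmonic gauge of Andersson and Moncrief \cite{AM1}. At the linear level, gravity then acts on the fluid only through the lapse. The lapse solves an elliptic equation, and its effect is integrable in time by (A3). The linear couplings of critical size which occur in \cite{BFW} are therefore absent.

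\subsubsection{The spatial averages}
As in \cite{Be,BFW}, averages are treated separately. In our gauge the averages of the fluid variables are quadratically small, by the constraint equations.

\subsubsection{The metric energy}
The Hessian of the lapse decays too slowly to be an error term in the equation for the shear. We remove it by taking a curl, which gives a Maxwell-type system like the one used in \cite{AM2}. The main remaining fluid source is a symmetrised gradient. After an integration by parts it is controlled by the contracted Bianchi identity and the constraints.

\subsubsection{The fluid energy}
We use a corrected energy and a div-curl inequality, an idea taken from \cite{FOOW,BFW} and going back to \cite{CM}. Our correction coefficient follows the logarithmic derivative of the sound speed, so that the damping agrees with the decay of $A$ at every time.

\subsubsection{Shock formation}
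In plane symmetry we derive Riccati equations by the method of Lax \cite{La}, in the form for balance laws used in \cite{RSt,OO}. The new issue is that the two characteristic speeds merge as $c_*\to0$, so the coefficients are controlled only if the solution decays at the linear rate until it breaks down. We obtain this decay from a one-sided gradient bound, periodicity, the momentum constraint and conservation of particle number.

\subsection{Outline of the paper}
Sections~\ref{sec:prelim} and~\ref{sec:gauge} contain the background solution and the gauge-fixed equations. Section~\ref{sec:stab} states the stability theorem and sets up the bootstrap argument. We estimate the averages, the metric and the fluid in Sections~\ref{sec:av}--\ref{sec:fluid}, and close the argument in Section~\ref{sec:boot}. Section~\ref{sec:shock} proves shock formation and the optimality of \eqref{rates2}.

\section{Preliminaries}\label{sec:prelim}
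\subsection{Field equations and background solutions}
Define the sound speed $c$, the logarithm $\ell$ of the particle density, the enthalpy $h$ and two auxiliary functions by
\[
c=\sqrt{p'},\qquad d\ell=\frac{d\rho}{\rho+p},\qquad h=(\rho+p)e^{-\ell},\qquad \varpi=\frac p\rho,\qquad b=\frac{d\log c}{d\ell}=\frac{1+\varpi}2\chi.
\]
Then $d\log h/d\ell=c^2$, and $\varpi\to0$ as $\rho\to0$. Since $\pa_\ell=(1+\varpi)\rho\pa_\rho$ and $\rho\pa_\rho\varpi=c^2-\varpi$, conditions (A1) and (A2) give at low density
\begin{equation}\label{symb}
|\pa_\ell^kb|+|\pa_\ell^k\varpi|+c^{-1}|\pa_\ell^kc|+\rho^{-1}|\pa_\ell^k\rho|\le C_k,\qquad 3|b|\le1-3c^2.
\end{equation}
The Euler equations read
\begin{equation}\label{euler}
u(\ell)+\bar\nabla_\mu u^\mu=0,\qquad \bar\nabla_uu+c^2\big(\bar\nabla\ell+u(\ell)u\big)=0.
\end{equation}

A star denotes the FLRW value of a quantity. We use conformal time, $d\tau=dt/a$, write a prime for $d/d\tau$ on functions of time, and set $\HH=a'/a$. After rescaling the lattice, the Friedmann equations are
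\begin{equation}\label{fried}
\ell_*=-3\log a,\qquad 3\HH^2=a^2\rho_*,\qquad \HH'=-\tfrac12(1+3\varpi_*)\HH^2.
\end{equation}

\begin{definition}[Weights]
We set
\[
\beta_1=3b_*,\quad \beta_2=1-3c_*^2,\quad A=\Big(\frac{c_*}{ah_*}\Big)^{1/2},\quad D=\frac A{c_*},\quad \omega=\frac1a+\HH D+\frac{\HH^2}{c_*}.
\]
\end{definition}
The velocity will be of size $A$ and the density contrast of size $D$. Error terms will be measured by $\omega$.

\begin{lemma}[Properties of the weights]\label{lem:w}
For large $\tau$ the following hold.
\begin{enumerate}
\item[(a)] $|\beta_1|\le\beta_2\le1$, $\ |\beta_1'|+|\beta_2'|\lesa\HH$, $\ c_*'=-\beta_1\HH c_*$ and $A'=-\frac12(\beta_1+\beta_2)\HH A$.
\item[(b)] $\HH^2AD\sim a^{-2}$, $\ a^{-1}\lesa\HH\lesa a^{-1/2}\lesa D\lesa a^{-1/5}$ and $a^{-3/4}\lesa A\le D$.
\item[(c)] $\HH/c_*\to0$ and $\int^\infty\omega\,d\tau<\infty$.
\item[(d)] $\int^\infty A\,d\tau<\infty$ if and only if \eqref{crit} holds. In that case $h_*$, $\tau^{-2}a$ and $t^{-2/3}a$ have positive limits, and $t^2\rho_*\to\frac43$.
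\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{app}. We use the following consequences of (b) without comment:
\[
\HH^2A^2\lesa a^{-2}\lesa\HH^2D\lesa a^{-1}\lesa AD\le D^2,\qquad \HH AD\lesa a^{-1},\qquad (a\HH)^{-1}\lesa D.
\]

\subsection{Notation and function space inequalities}
Fix an integer $s\ge3$. The symbol $\pa$ stands for spatial coordinate derivatives. Sobolev norms and averages $(\cdot)_\av$ are taken componentwise with the measure $dx$. Constants in $\lesa$, $\sim$ and $O(\cdot)$ depend only on $s$, the lattice and the equation of state, unless stated otherwise.

We freely use the Poincar\'e inequality, the embedding $H^s\subset C^1$, the product estimates $H^{s-1}\cdot H^k\subset H^k$ for $0\le k\le s-1$, the algebra and composition estimates in $H^k$ for $k\ge2$, and
\[
\|[\pa^I,f_1]f_2\|_{L^2}\lesa\|\pa f_1\|_{H^{s-1}}\|f_2\|_{H^{|I|-1}},\qquad 1\le|I|\le s;
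\]
see \cite{Maj}. By \eqref{symb}, the composition estimates for $c/c_*$ and $\rho/\rho_*$, as functions of $\ell-\ell_*$, are uniform in time.

\section{Gauge-fixed system}\label{sec:gauge}
\subsection{The rescaled equations}
\begin{definition}[Gauge and variables]
We write
\[
\bar g=a^2\big(-N^2d\tau^2+g_{ij}(dx^i+X^id\tau)(dx^j+X^jd\tau)\big).
\]
Let $\nu$ be the future unit normal of the slices and $k$ their second fundamental form, with $\tr k>0$ for expansion. The gauge conditions are
\begin{equation}\label{gauge}
k=a(\HH g+\Sigma),\qquad\tr_g\Sigma=0,\qquad\pa_i\big(\sqrt{\det g}\,g^{ij}\big)=0,\qquad X_\av=0.
\end{equation}
The fluid variables are defined by
\[
u=W\nu+a^{-1}v^i\pa_i,\quad W=\sqrt{1+|v|^2},\quad\varphi=\ell-\ell_*,\quad r=c_*\varphi,\quad U=(r,v_1,v_2,v_3).
\]
We also set $\mu=a^2(\rho+p)$, $\ \pa_0=\pa_\tau-\mc L_X$ and $\pav=W\pa_0+N\nabla_v$.
\end{definition}

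Indices, $|\cdot|$, $\nabla$, $\Delta$, $\dv$, $\Ric$ and $R$ now refer to $g$, and $\TF$ denotes the symmetric trace-free part. We write $\og=g_\av$ and $\mathring\Delta=\og^{ij}\pa_i\pa_j$, where $\og^{ij}$ is the inverse of $\og$. A product $\Psi_1*\Psi_2$ is a sum of contractions whose coefficients are smooth functions of $g$ and $N$.

\begin{proposition}[Structure of the gauge-fixed system]
A solution of \eqref{EE} in the gauge \eqref{gauge} satisfies
\begin{subequations}
\begin{align}
\pa_0g&=Z:=2N\Sigma+2\HH(N-1)g,\label{eg}\\
\pa_0\Sigma+\HH\Sigma&=-NE+(\nabla^2N)^\TF+Q,\label{eS}\\
R&=|\Sigma|^2+2a^2(\rho-\rho_*)+2\mu|v|^2,\label{ham}\\
J:=\dv\Sigma&=-\mu Wv,\label{mom}\\
\Delta N-\tfrac32\mu_*(N-1)&=Nf,\label{lapse}
\end{align}
\end{subequations}
where
\begin{gather*}
E=\Ric^\TF+\HH\Sigma,\qquad Q_{ij}=2N\Sigma_{il}\Sigma^l_j+N\mu(v\otimes v)^\TF_{ij},\\
f=|\Sigma|^2+\mu|v|^2+\tfrac12a^2\big(\rho-\rho_*+3(p-p_*)\big).
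\end{gather*}
The Euler equations become
\begin{subequations}
\begin{align}
\pav\varphi+\frac{v^i}W\pa_0v_i+N\dv v&=G:=-3\HH W(N-1)-v^i\pa_iN+\frac{Z(v,v)}{2W},\label{e1}\\
\pav v_i+(1-3c^2)\HH Wv_i&+c^2(N\pa_i\varphi+v_i\pav\varphi)=-W^2\pa_iN.\label{e2}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}
With $\gamma=a^2g$, the standard $3+1$ equations \cite{CB} are $\pa_0\gamma=2aNk$ and
\begin{gather*}
\pa_0k_{ij}=a\nabla_i\nabla_jN-aN\big(R_{ij}+k_{ij}\tr_\gamma k-2\gamma^{lm}k_{il}k_{jm}-\mu v_iv_j-\tfrac12(\rho-p)\gamma_{ij}\big),\\
\pa_0\tr_\gamma k=a\Delta_\gamma N-aN\big(|k|_\gamma^2+\tfrac12(\rho+3p)+(\rho+p)|v|^2\big),\\
R[\gamma]-|k|_\gamma^2+(\tr_\gamma k)^2=2\rho+2(\rho+p)|v|^2,\qquad \dv_\gamma k-d\tr_\gamma k=-a(\rho+p)Wv.
\end{gather*}
Insert $k=a(\HH g+\Sigma)$ and use \eqref{fried}, which implies $\HH'-\HH^2=-\frac12\mu_*$. This gives \eqref{eg} and \eqref{ham}--\eqref{lapse}, and it gives \eqref{eS} up to a multiple of $g$. The multiple vanishes because $\tr_g\pa_0\Sigma=\langle Z,\Sigma\rangle=\tr_gQ$.

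For the fluid, $aN\,u(\ell)=\pav\varphi-3\HH W$, and $\bar\nabla_uu$ is dual to $\iota_udu^\flat$. We compute
\[
aN\bar\nabla_\mu u^\mu=\pa_0W+3\HH NW+\dv(Nv),\qquad N(\iota_udu^\flat)_i=\pav v_i+\HH Wv_i+W^2\pa_iN.
\]
Since $W\pa_0W=v^i\pa_0v_i-\frac12Z(v,v)$, the equations \eqref{euler} yield \eqref{e1} and \eqref{e2}.
\end{proof}

\subsection{Local theory}
We use the standard local theory of \eqref{EE} in wave gauge, where the equations form a symmetric hyperbolic system as long as $0<\rho<\rho_{\max}$ \cite{CB,Maj}. Smooth data have a unique maximal globally hyperbolic development, and compact parts of it depend continuously on the data. The local existence time is bounded below on sets of data which satisfy the bounds in the next proposition.

\begin{proposition}[Existence and continuation]\label{prop:local}
Data at time $\tau_0$ which satisfy the first three conditions in \eqref{gauge} launch a smooth solution in this gauge on a maximal interval $[\tau_0,\tau_+)$. If $\tau_+<\infty$, then the following cannot all hold on this interval: $g$ is uniformly positive definite and bounded in $H^{s+1}$; $\Sigma,\varphi,v$ are bounded in $H^s$; and $\rho$ stays in a compact subset of $(0,\rho_{\max})$.
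\end{proposition}

\begin{proof}
Develop the data at a time $\tau_2$ in wave gauge, with unit lapse and zero shift initially. The size of the resulting slab and a $C^{2,\alpha}$ bound for the metric, for some $\alpha>0$, depend only on the listed bounds. The mean curvature of graphs over the slice is then a map from a ball in $W^{2,6}$ to $L^6$ with uniformly continuous derivative. Its derivative at zero is
\begin{equation}\label{jacobi}
\Delta_\gamma-|k|_\gamma^2-\Ric[\bar g](\nu,\nu),
\end{equation}
which is uniformly invertible because $\Ric[\bar g](\nu,\nu)\ge\rho/2$. The inverse function theorem gives graphs of constant mean curvature $3\HH(\tau)/a(\tau)$ for $\tau$ in an interval of uniform length around $\tau_2$. They are smooth by elliptic regularity. Since $\HH/a$ has negative derivative, their lapse is positive by the maximum principle, so they form a foliation. They agree with the slices already constructed, because compact Cauchy surfaces of a given nonzero constant mean curvature are unique under the strong energy condition \cite{MT}.

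Harmonic coordinates $x^i+\xi^i$, with $\xi^i$ periodic, solve a linear elliptic equation on each slice. They are unique up to translation and can be chosen smoothly in $\tau$, with the translation fixed by $X_\av=0$. They are coordinates as long as the Gram matrix $g^{ij}$ of their differentials is positive definite, which is an open condition. Taking $\tau_2=\tau_0$ proves existence. Taking $\tau_2$ close to $\tau_+$ proves the continuation statement.
\end{proof}

\section{The nonlinear stability theorem}\label{sec:stab}
We define the total norm
\[
S(\tau)=|\og-\delta|+a\big(\|\pa g\|_{H^s}+\|\Sigma\|_{H^s}\big)+A^{-1}\|U\|_{H^s}.
\]

\begin{theorem}[Lifespan and future stability]\label{thm:stab}
Let $p$ be admissible and $s\ge3$. There are $\tau_1,\ve_0,C_0>0$ with the following property. If $\tau_0\ge\tau_1$ and data as in Proposition~\ref{prop:local} satisfy $S_0:=S(\tau_0)\le\ve_0$, then the solution exists and obeys $S(\tau)\le C_0S_0$ for as long as
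\begin{equation}\label{life}
S_0\int_{\tau_0}^\tau A\le\ve_0.
\end{equation}
If \eqref{crit} holds, then the solution is future global and future causally geodesically complete. In this case there is a constant metric $g_\infty$ such that, with $C$ depending also on $\tau_0$,
\begin{equation}\label{asym}
\begin{gathered}
\|g-g_\infty\|_{H^{s+1}}+\|\Sigma\|_{H^s}+\|N-1\|_{H^{s+2}}+\|X\|_{H^{s+1}}\le CS_0\tau^{-2},\\
c_*^{1/2}\|\varphi\|_{H^s}+c_*^{-1/2}\|v\|_{H^s}\le CS_0\tau^{-1}.
\end{gathered}
\end{equation}
\end{theorem}

\begin{proof}
We may assume $S_0>0$. We make the bootstrap assumption
\begin{equation}\label{boot}
S\le\ve\quad\text{on }[\tau_0,\tau].
\end{equation}
Proposition~\ref{prop:boot} below shows, for $\ve$ small and $\tau_0$ large, that
\[
S(\tau)^2\le C_1\Big(S_0^2+\eta(\tau_0)\ve^2+\ve^3\int_{\tau_0}^\tau A\Big),
\]
where $C_1\ge1$ is independent of $\ve$ and $\tau_0$, and $\eta(\tau_0)\to0$ as $\tau_0\to\infty$. Take $C_0=2\sqrt{C_1}$ and $\ve=C_0S_0$. Choose $\tau_1$ large and $\ve_0$ small, so that in particular $C_1\eta\le\frac14$ and $C_1C_0\ve_0\le\frac14$. Under \eqref{life} we obtain $S^2\le\frac34\ve^2$, which improves \eqref{boot}. Continuity and Proposition~\ref{prop:local} prove the first claim.

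Suppose that \eqref{crit} holds. By Lemma~\ref{lem:w}(d) we may enlarge $\tau_1$ so that $\int_{\tau_1}^\infty A\le1$, and then \eqref{life} holds for all $\tau$. Moreover $a\sim\tau^2$, $\HH\sim\tau^{-1}$ and $AD\sim\tau^{-2}$. The estimate \eqref{avg} below gives $|\og'|\le C\ve\tau^{-3}$. Together with \eqref{boot} and Lemma~\ref{lem:NX}, this proves \eqref{asym}.

Finally, let $\mathsf e\nu+\xi$ be the tangent of a future causal geodesic with affine parameter $\varsigma$, where $\xi$ is tangent to the slices. Then $|\xi|_\gamma\le\mathsf e$ and
\[
\frac{d\tau}{d\varsigma}=\frac{\mathsf e}{aN},\qquad\frac{d\mathsf e}{d\varsigma}=-k(\xi,\xi)-\mathsf e\,\xi(\log N).
\]
Hence $d\log\mathsf e/d\tau\lesa|\Sigma|+|\pa N|\lesa a^{-1}$, so $\mathsf e$ is bounded above and $\varsigma\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i), apart from the lower bound]
By Lemma~\ref{lem:bianchi}, the homogeneous solution has $S(\tau_0)\le\ve_0/2$ for some $\tau_0\ge\tau_1$, after a linear change of coordinates. By Cauchy stability, the developments of nearby data are close to it on a slab containing this slice. Since \eqref{jacobi} is invertible, the implicit function theorem gives a nearby slice with the same constant mean curvature; this reduction is standard, see \cite[Section 14]{RS18} and \cite{FK}. The harmonic coordinates on that slice are close to the original ones. Each step loses finitely many derivatives, so $S(\tau_0)\le\ve_0$ if the data are close in a Sobolev norm of sufficiently high order. Now apply Theorem~\ref{thm:stab} and Lemma~\ref{lem:w}(d).
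\end{proof}

From here to the end of Section~\ref{sec:boot} we assume \eqref{boot}, with $\ve$ small and $\tau_0$ large. We do not assume \eqref{crit}.

\subsection{Preliminary estimates}
By \eqref{boot} we have $\|g-\og\|_{H^{s+1}}\lesa\ve a^{-1}$ and $\|\varphi\|_{H^s}\le\ve D$. In harmonic coordinates $R_{ij}=-\frac12g^{lm}\pa_l\pa_mg_{ij}+\pa g*\pa g$, and therefore
\begin{equation}\label{ric}
\|\Ric+\tfrac12\mathring\Delta g\|_{H^{s-1}}+|\Ric_\av|+|R_\av|\lesa\ve^2a^{-2}.
\end{equation}

\begin{lemma}[Source terms]\label{lem:src}
We have
\[
\|R\|_{H^s}+\|f\|_{H^s}\lesa\ve\HH^2D,\qquad\|J\|_{H^s}\lesa\ve\HH^2A,\qquad a^2|\rho_\av-\rho_*|+|f_\av|\lesa\ve^2a^{-2}.
\]
\end{lemma}
\begin{proof}
In $H^s$, the terms $|\Sigma|^2$ and $\mu|v|^2$ are $O(\ve^2a^{-2})$, while $a^2(\rho-\rho_*)$ and $a^2(p-p_*)$ are $O(\ve\HH^2D)$. With \eqref{ham} and \eqref{mom} this gives the first two bounds. Averaging \eqref{ham} and using \eqref{ric} gives the bound on $\rho_\av-\rho_*$. Finally, $|p''|\lesa c^2/\rho$ implies
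\[
a^2|p-p_*-c_*^2(\rho-\rho_*)|\lesa\HH^2r^2\lesa\ve^2a^{-2},
\]
and the bound on $f_\av$ follows.
\end{proof}

\begin{lemma}[Lapse and shift]\label{lem:NX}
We have
\begin{gather*}
\|\pa N\|_{H^{s+1}}\lesa\ve\HH^2D,\qquad\|N-1\|_{H^{s+2}}\lesa\ve AD,\\
\|Z\|_{H^s}+\|X\|_{H^{s+1}}+\|\pa_\tau g\|_{H^s}\lesa\ve a^{-1},\qquad\|Q\|_{H^s}\lesa\ve^2a^{-2}.
\end{gather*}
\end{lemma}
\begin{proof}
Write $N=1+m+\tilde N$, with $m$ constant in space and $\tilde N_\av=0$. Then \eqref{lapse} reads
\[
\mathring\Delta\tilde N-\tfrac32\mu_*m=(1+m)f+(f+\tfrac32\mu_*)\tilde N-(g^{ij}-\og^{ij})\pa_i\pa_j\tilde N.
\]
Invert $\mathring\Delta$ on the part with zero average. Since $\mu_*\sim\HH^2$, the coefficients of $\tilde N$ on the right are small, and we get $\|\tilde N\|_{H^{s+2}}\lesa(1+|m|)\ve\HH^2D$. The average of the equation then gives $\HH^2|m|\lesa(1+|m|)\ve^2a^{-2}$. As $a^{-2}\HH^{-2}\sim AD$ is small, $|m|\lesa\ve^2AD$. The bounds on $N$, $Z$ and $Q$ follow.

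Differentiating the harmonic coordinate condition in time gives
\[
\pa_i\Big(\sqrt{\det g}\,\big(g^{il}g^{jm}-\tfrac12g^{ij}g^{lm}\big)(Z+\mc L_Xg)_{lm}\Big)=0.
\]
For $g=\delta$, the terms containing $X$ reduce to the Euclidean Laplacian of $X^j$. Since $X_\av=0$,
\[
\|X\|_{H^{s+1}}\lesa\|Z\|_{H^s}+\|g-\delta\|_{H^{s+1}}\|X\|_{H^{s+1}}.
\]
We absorb the last term, and then use $\pa_\tau g=Z+\mc L_Xg$.
\end{proof}

\section{Estimates for the spatial averages}\label{sec:av}
\begin{proposition}\label{prop:av}
The averages satisfy
\[
A^{-1}|U_\av|\lesa\ve^2D,\qquad a|\Sigma_\av|\lesa S_0+\ve^2D,\qquad|\og-\delta|\lesa S_0+\ve\int_{\tau_0}^\tau\omega,
\]
and
\begin{equation}\label{avg}
|\og'|\lesa\ve a^{-2}\big(a(\tau_0)+\HH^{-1}\big).
\end{equation}
\end{proposition}
\begin{proof}
We have $a^2(\rho-\rho_*)=\mu_*(\varphi+O(\varphi^2))$. Lemma~\ref{lem:src} therefore gives $|\varphi_\av|\lesa\ve^2D^2$, that is, $|r_\av|\lesa\ve^2AD$. The momentum constraint can be written as
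\[
\mu_*v_i=-\og^{jl}\pa_l\Sigma_{ij}+O(\ve^2a^{-2})+O(\ve^2\HH^2AD).
\]
The first term on the right has zero average, so $|v_\av|\lesa\ve^2AD$.

Next, \eqref{eS} is equivalent to
\[
\pa_\tau\Sigma+2\HH\Sigma=\mc L_X\Sigma-\HH(N-1)\Sigma+Q-N\Ric^\TF+(\nabla^2N)^\TF.
\]
The first three terms on the right are $O(\ve^2a^{-2})$. Up to errors of the same size, the last two are second derivatives of $g$ and $N$ with coefficients that are constant in space; here we use \eqref{ric} and $|N-N_\av|\lesa\ve a^{-1}$. Thus $|(a^2\Sigma_\av)'|\lesa\ve^2$. By \eqref{fried} we have $(1/\HH)'\ge\frac12$, so $\tau-\tau_0\le2/\HH$ and
\[
a^2|\Sigma_\av|\lesa a(\tau_0)S_0+\ve^2\HH^{-1}.
\]
This proves the second bound. The third follows from $|\pa_\tau g|\lesa\ve a^{-1}$. Finally, $(\mc L_Xg)_\av=O(\ve^2a^{-2})$, so the average of \eqref{eg} gives $|\og'|\lesa|\Sigma_\av|+\ve\HH AD$. This implies \eqref{avg}.
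\end{proof}

\section{Energy estimates for the metric perturbations}\label{sec:met}
\subsection{The curl system}
For a symmetric two-tensor $\Psi$, let $(\curl\Psi)_{ij}$ be the symmetric part of $\epsilon_i{}^{lm}\nabla_l\Psi_{mj}$, where $\epsilon$ is the volume form of $g$. This operator is formally self-adjoint and annihilates multiples of $g$. In three dimensions the curvature tensor is determined by $\Ric$, and commuting derivatives gives the standard identities
\begin{equation}\label{curl}
\curl(\nabla^2N)^\TF=\Ric*\nabla N,\qquad\curl\curl\Sigma=-\Delta\Sigma+\tfrac32(\nabla J)^\TF+\Ric*\Sigma.
\end{equation}
We set $B=\curl\Sigma$. By \eqref{boot}, $\|E\|_{H^{s-1}}+\|B\|_{H^{s-1}}\lesa\ve a^{-1}$.

\begin{lemma}\label{lem:EB}
The tensors $E$ and $B$ satisfy
\[
\pa_0E+\HH E=N\curl B+\tfrac12N(\nabla J)^\TF+G_E,\qquad\pa_0B+\HH B=-N\curl E+G_B,
\]
where $\|G_E\|_{H^{s-1}}+\|G_B\|_{H^{s-1}}\lesa\ve\omega a^{-1}$. Moreover $\|\dv E\|_{H^{s-1}}\lesa\ve\HH^2D$.
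\end{lemma}
\begin{proof}
Taking the curl of \eqref{eS} gives the second equation, with
\[
G_B=Z*\nabla\Sigma+\nabla Z*\Sigma+E*\nabla N+\Ric*\nabla N+\curl Q.
\]
By Lemma~\ref{lem:NX} this is $O(\ve^2a^{-2})$ in $H^{s-1}$.

The variation formula for the Ricci tensor reads
\[
\pa_0R_{ij}=-\tfrac12\Delta Z_{ij}+\nabla_{(i}(\dv Z)_{j)}-\tfrac12\nabla_i\nabla_j\tr_gZ+\Ric*Z.
\]
Inserting \eqref{eg}, we obtain
\begin{align*}
\pa_0(\Ric^\TF)={}&-N\Delta\Sigma+2N(\nabla J)^\TF-\HH(\nabla^2N)^\TF\\
&+\nabla N*\nabla\Sigma+\nabla^2N*\Sigma+\Ric*Z.
\end{align*}
By \eqref{eS},
\[
\pa_0(\HH\Sigma)=-\HH E+\HH(\nabla^2N)^\TF+(\HH'-\HH^2)\Sigma-\HH(N-1)E+\HH Q.
\]
Add these and use \eqref{curl}. This gives the first equation, and each term of $G_E$ is $O(\ve a^{-2})$ in $H^{s-1}$. The contracted Bianchi identity gives $\dv E=\frac16dR+\HH J$, so the last claim follows from Lemma~\ref{lem:src}.
\end{proof}

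\subsection{The higher-order energy}
\begin{definition}[Metric energy]
With $\pa^I$ acting on components, we set
\[
\mc E_g=\sum_{|I|\le s-1}\int_{\TT^3}\big(|\pa^IE|^2+|\pa^IB|^2\big)\sqrt{\det g}\,dx.
\]
\end{definition}

\begin{proposition}\label{prop:met}
We have $a^2\mc E_g\lesa S^2$, and
\[
(a^2\mc E_g)'\lesa\ve^2\omega,\qquad a\big(\|\pa g\|_{H^s}+\|\pa\Sigma\|_{H^{s-1}}\big)\lesa a\,\mc E_g^{1/2}+\ve D.
\]
\end{proposition}
\begin{proof}
The first bound is immediate. For the second, apply $\pa^I$ to the equations of Lemma~\ref{lem:EB} and pair with $\pa^IE$ and $\pa^IB$. The damping terms contribute $-2\HH\mc E_g$ to $\mc E_g'$. After integration by parts, the curl terms cancel up to a term containing $\nabla N$, and the transport terms $X^l\pa_l$ leave terms containing $\pa X$ or $\pa g$. These terms, the commutators with $\pa^I$, and the time derivative of the inner product contribute at most a constant times
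\[
\big(\|\pa g\|_{H^s}+\|\pa N\|_{H^s}+\|X\|_{H^{s+1}}+\|\pa_\tau g\|_{H^s}\big)\mc E_g\lesa\ve^3a^{-3}.
\]
The terms $G_E$ and $G_B$ contribute $O(\ve^2\omega a^{-2})$.

It remains to estimate the pairing of $\pa^IE$ with $\pa^I(N(\nabla J)^\TF)$. Replacing $N$ by $1$ and $g$ by $\og$ costs $O(\ve AD\|E\|_{H^{s-1}}\|J\|_{H^s})$. Since $\tr_gE=0$, we may drop the trace part of $\pa J$ at the same cost. We then integrate by parts to produce the divergence of $E$, and if $|I|=s-1$ we move one derivative back onto $J$. The pairing is thus bounded by a constant times
\[
\|J\|_{H^s}\big(\|\dv E\|_{H^{s-2}}+\ve AD\|E\|_{H^{s-1}}\big)\lesa\ve^2\HH^2AD\,(\HH^2+a^{-1})\lesa\ve^2a^{-3}.
\]
Since $a^{-1}\le\omega$, this proves the differential inequality.

For the last bound, \eqref{ric} and $\Ric=E-\HH\Sigma+\frac13Rg$ give
\[
\|\mathring\Delta g\|_{H^{s-1}}\lesa\|E\|_{H^{s-1}}+\ve Da^{-1}.
\]
Similarly, \eqref{curl} gives $\|\mathring\Delta\Sigma\|_{H^{s-2}}\lesa\|B\|_{H^{s-1}}+\|J\|_{H^{s-1}}+\ve^2a^{-2}$. We conclude by Lemma~\ref{lem:src} and by inverting $\mathring\Delta$.
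\end{proof}

\section{Energy estimates for the fluid}\label{sec:fluid}
\subsection{The symmetric hyperbolic system}
Let $\beta=\diag(\beta_1,\beta_2,\beta_2,\beta_2)$, and define spatially constant matrices $\mc A^l$ by
\[
\mc A^l\pa_lU=(\og^{lj}\pa_lv_j,\ \pa_1r,\ \pa_2r,\ \pa_3r).
\]

\begin{lemma}\label{lem:sym}
The fluid variables satisfy
\begin{equation}\label{eU}
\pa_\tau U+(c_*\mc A^l+\mc B^l)\pa_lU+\HH\beta U=F,\qquad\|\mc B^l\|_{H^s}\lesa\ve A,\qquad\|F\|_{H^s}\lesa\ve\omega A.
\end{equation}
There is a symmetric matrix $M$ such that the matrices $M^l=M(c_*\mc A^l+\mc B^l)$ are symmetric, and
\begin{equation}\label{Mest}
\|M-\diag(1,\og^{-1})\|_{H^s}\lesa\ve D,\qquad|\pa_\tau M|+|\pa M^l|\lesa\ve A,\qquad|\pa_\tau U|\lesa\ve c_*A.
\end{equation}
\end{lemma}
\begin{proof}
Let $\kappa=c/c_*$ and $\Pi^{ij}=g^{ij}-W^{-2}v^iv^j$. Then $\Pi^{ij}v_j=W^{-2}v^i$, and so
\[
\Pi^{ij}(N\pa_j\varphi+v_j\pav\varphi)=N\nabla^i\varphi+W^{-1}v^i\pa_0\varphi.
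\]
Multiply \eqref{e1} by $\kappa^2c_*$ and \eqref{e2} by $\Pi$, and use $c_*\pa_0\varphi=\pa_0r+\beta_1\HH r$. We find
\begin{align*}
\kappa^2\pav r+\kappa^2c_*\Big(\frac{v^i}W\pa_0v_i+N\dv v\Big)+\kappa^2W\beta_1\HH r&=\kappa^2c_*G,\\
\Pi^{ij}\pav v_j+\kappa^2c_*\Big(\frac{v^i}W\pa_0r+N\nabla^ir\Big)+(1-3c^2+\beta_1c^2\varphi)\HH\frac{v^i}W&=-W^2\Pi^{ij}\pa_jN.
\end{align*}
The coefficients of $\pa_\tau U$ and $\pa_lU$ are the symmetric matrices
\[
M=\begin{pmatrix}\kappa^2W&\kappa^2c_*v^j/W\\ \kappa^2c_*v^i/W&W\Pi^{ij}\end{pmatrix},\qquad
M^l=N\begin{pmatrix}\kappa^2v^l&\kappa^2c_*g^{lj}\\ \kappa^2c_*g^{il}&v^l\Pi^{ij}\end{pmatrix}-X^lM.
\]
In $H^s$, the quantities $\kappa-1$ and $N-1$ are $O(\ve D)$, while $v$, $X$ and $g-\og$ are $O(\ve A)$. This gives the first bound in \eqref{Mest}. Every entry of $M^l$ carries a factor $c_*$, $v$ or $X$, and $c_*D=A$. Hence $\mc B^l:=M^{-1}M^l-c_*\mc A^l$ and $\pa M^l$ obey the stated bounds.

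After multiplying the system by $M^{-1}$, the remaining terms form $F$. They have the following sizes in $H^s$:
\begin{itemize}
\item terms containing $\pa N$ are $O(\ve\HH^2D)=O(\ve A\HH^2/c_*)$;
\item the term containing $\HH(N-1)$, and the difference between the damping terms and $\HH\beta U$, are $O(\ve A\HH D)$;
\item products of $v$ with $\pa g$, $\pa X$ or $Z$ are $O(\ve^2Aa^{-1})$.
\end{itemize}
This proves \eqref{eU}. Since $A+\HH+\omega\lesa c_*$, it follows that $|\pa_\tau U|\lesa\ve c_*A$ and $|\pa_\tau\varphi|\lesa\ve A$. From $\log\kappa=\int_{\ell_*}^{\ell_*+\varphi}b\,d\ell$ we get $|\pa_\tau\kappa|\lesa|\pa_\tau\varphi|+\HH|\varphi|\lesa\ve A$. The bound on $\pa_\tau M$ follows.
\end{proof}

\subsection{The corrected energy}
\begin{definition}[Corrected fluid energy]
Write $U_I=(r_I,v_I)=\pa^IU$. We set
\[
\mc E_f=\sum_{|I|\le s-1}\int_{\TT^3}\og^{ij}\big(\pa_iU_I\cdot M\pa_jU_I+\theta\,(v_I)_i\,\pa_jr_I\big)dx,\qquad\theta=\frac{(\beta_2-\beta_1)\HH}{c_*}.
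\]
\end{definition}

\begin{proposition}\label{prop:fluid}
We have $\mc E_f\sim\|\pa U\|_{H^{s-1}}^2$ and $(A^{-2}\mc E_f)'\lesa\ve^2(\omega+\ve A)$.
\end{proposition}
\begin{proof}
The correction term does not change if a constant is subtracted from $v_I$. By the Poincar\'e inequality it is $O(\theta\|\pa U_I\|_{L^2}^2)$. As $\theta\to0$, the equivalence follows from \eqref{Mest}.

In the rest of the proof, $\|\cdot\|$ is the $L^2(dx)$ norm with indices contracted by $\og$, and $\dv v_I=\og^{ij}\pa_i(v_I)_j$. We write $\simeq$ for equality up to $O(\ve^2A^2(\omega+\ve A))$.

By the commutator estimate, $U_I$ and $\pa_jU_I$ solve \eqref{eU} with right hand sides that are $O(\ve A(\omega+\ve A))$ in $L^2$. The energy identity for symmetric systems, \eqref{Mest} and $|\og'|\lesa\ve a^{-1}$ give
\[
\frac d{d\tau}\int\og^{ij}\pa_iU_I\cdot M\pa_jU_I\simeq-2\HH\big(\beta_1\|\pa r_I\|^2+\beta_2\|\pa v_I\|^2\big).
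\]
For the correction term, note that $|\theta'|+\HH\theta\lesa\HH^2/c_*\le\omega$. Integrating by parts and using \eqref{eU}, we obtain
\begin{align*}
\frac d{d\tau}\int\theta\,\og^{ij}(v_I)_i\pa_jr_I&\simeq\theta\int\big(\og^{ij}\pa_\tau(v_I)_i\,\pa_jr_I-\dv v_I\,\pa_\tau r_I\big)\\
&\simeq(\beta_2-\beta_1)\HH\big(\|\dv v_I\|^2-\|\pa r_I\|^2\big).
\end{align*}
Since $\og$ is constant in space, Plancherel's identity gives $\|\dv v_I\|\le\|\pa v_I\|$. As $\beta_2\ge\beta_1$, the sum of all the right hand sides is at most
\[
-(\beta_1+\beta_2)\HH\sum_{|I|\le s-1}\big(\|\pa r_I\|^2+\|\pa v_I\|^2\big)\simeq-(\beta_1+\beta_2)\HH\mc E_f=\frac{2A'}A\mc E_f.
\]
Multiplying by $A^{-2}$ completes the proof.
\end{proof}

\section{Improving the bootstrap assumption}\label{sec:boot}
\begin{proposition}\label{prop:boot}
Let $\eta(\tau_0)=\int_{\tau_0}^\infty\omega+\sup_{\tau\ge\tau_0}D$, which tends to zero as $\tau_0\to\infty$. Under \eqref{boot},
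\[
S(\tau)^2\lesa S_0^2+\eta(\tau_0)\ve^2+\ve^3\int_{\tau_0}^\tau A.
\]
\end{proposition}
\begin{proof}
Integrating Propositions~\ref{prop:met} and~\ref{prop:fluid} bounds $a^2\mc E_g+A^{-2}\mc E_f$ by the right hand side. By the same propositions, these energies control $a\|\pa g\|_{H^s}$, $a\|\pa\Sigma\|_{H^{s-1}}$ and $A^{-1}\|\pa U\|_{H^{s-1}}$, up to $O(\ve D)$. The rest of $S$ is controlled by the Poincar\'e inequality and Proposition~\ref{prop:av}.
\end{proof}
This completes the proof of Theorem~\ref{thm:stab}.

\section{Shock formation and optimality of the decay rate}\label{sec:shock}
We now consider plane-symmetric solutions. Rotate the coordinates so that $\sin(k_0x)$, with $x=x^1$, is a function on $\TT^3$ for some $k_0>0$. Where the gradient of the area of the symmetry orbits is timelike, we can use areal coordinates:
\[
\bar g=-K^{-2}dT^2+e^{2\lambda}dx^2+e^{2T}\big((dx^2)^2+(dx^3)^2\big),\qquad u=K(\cosh\psi\,\pa_T+\sinh\psi\,\eth).
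\]
Here $\eth=K^{-1}e^{-\lambda}\pa_x$, and all unknowns depend only on $(T,x)$. The FLRW solution has $T=\lambda=\log a$ and $K=\HH/a$. In this section we regard background quantities as functions of $T=\log a$, so that $dT=\HH\,d\tau$.

Define $\hat\ell$ by $\rho(\hat\ell)=3K^2$. A hat on a thermodynamic or background quantity denotes its value when $\ell$, respectively $\ell_*$, equals $\hat\ell$. Let $\zeta(\ell)$ be a primitive of $c$, and set
\[
\phi=\ell-\hat\ell,\qquad w_\pm=\psi\pm(\zeta-\hat\zeta),\qquad z=(w_+,w_-)/\hat c,\qquad q_\pm=\eth w_\pm.
\]
For $0<\ve\le1$ we prescribe at $T=T_0$
\begin{equation}\label{data}
\hat\ell=-3T_0,\qquad\lambda=T_0,\qquad w_\pm=\pm\ve A(T_0)\,k_0^{-1}\sin(k_0x).
\end{equation}
Geometrically, the initial metric is flat, the fluid is at rest, and the principal curvatures are $(\rho-K^2)/(2K)$, $K$ and $K$, with $K$ constant. These data satisfy the constraints, and they converge in $C^\infty$ to the FLRW data as $\ve\to0$. Their development inherits the symmetry. Let $[T_0,T_+)$ be the maximal interval on which it is smooth in areal coordinates.

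\begin{theorem}[Shock formation and sharp decay]\label{thm:shock}
Let $p$ be admissible and $T_0$ sufficiently large. On $[T_0,T_+)$ we have $|z|\lesa\ve D$ and $|\hat\ell+3T|+|\lambda-T|\le1$.
\begin{enumerate}
\item[(a)] If \eqref{crit} fails, then $T_+<\infty$ and
\begin{equation}\label{Tplus}
\ve\int_{T_0}^{T_+}\frac A\HH\,dT\sim1.
\end{equation}
The scalar $|\bar\nabla_\mu u^\mu|+|\bar\nabla_uu|$ is unbounded as $T\to T_+$, and the maximal development is future timelike geodesically incomplete.
\item[(b)] If \eqref{crit} holds and $\ve$ is small, then $T_+=\infty$, and in the gauge \eqref{gauge} the solution satisfies $\liminf_{\tau\to\infty}A^{-1}\|U\|_{C^1}>0$.
\end{enumerate}
\end{theorem}

By Cauchy stability on compact time intervals, the perturbations can be posed on any other FLRW slice. Hence this theorem proves the remaining parts of Theorem~\ref{thm:main}. Note that \eqref{Tplus} matches \eqref{life}.

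\subsection{The equations in areal coordinates}
Let $\varrho=\rho+(\rho+p)\sinh^2\psi$, $\ P=p+(\rho+p)\sinh^2\psi$ and $j=(\rho+p)\sinh\psi\cosh\psi$. The two constraints and the $xx$-component of \eqref{EE} are
\[
K^2(2\pa_T\lambda+1)=\varrho,\qquad2K\eth K=j,\qquad-2K\pa_TK-3K^2=P.
\]
Equivalently,
\begin{equation}\label{areal}
\pa_T\lambda=f_2:=\frac{3\varrho}{2\hat\rho}-\frac12,\qquad\eth\hat\ell=f_1:=\frac{3j}{\hat\rho+\hat p},\qquad\pa_T\hat\ell=f_0:=-3-3\frac{P-\hat p}{\hat\rho+\hat p}.
\end{equation}
It follows that $[\pa_T,\eth]=f_3\eth$, where $f_3=2-3(\rho-p)/(2\hat\rho)$.

Let $u_\perp=K(\sinh\psi\,\pa_T+\cosh\psi\,\eth)$. The fluid has expansion rate $\vartheta_2=K\cosh\psi$ along the orbits. Its expansion rate $\vartheta_1$ along $u_\perp$ and its acceleration $\bar\nabla_uu=\alpha u_\perp$ are given by
\begin{equation}\label{kin}
\vartheta_1=u_\perp(\psi)+Kf_2\cosh\psi-\frac{j\sinh\psi}{2K},\qquad\alpha=u(\psi)+Kf_2\sinh\psi-\frac{j\cosh\psi}{2K}.
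\end{equation}
The Euler equations are
\begin{equation}\label{euler1d}
u(\ell)+\vartheta_1+2\vartheta_2=0,\qquad\alpha+c^2u_\perp(\ell)=0.
\end{equation}
Add $\pm c$ times the first equation to the second, and divide by $K(\cosh\psi\pm c\sinh\psi)$. Using \eqref{areal} for the derivatives of $\hat\zeta$, we obtain
\begin{equation}\label{riem}
L_\pm w_\pm=F_\pm,\qquad L_\pm=\pa_T+V_\pm\eth,\qquad V_\pm=\frac{\tanh\psi\pm c}{1\pm c\tanh\psi},
\end{equation}
where
\[
F_\pm=-V_\pm f_2+\frac{3j}{2\hat\rho}\mp\frac{2c}{1\pm c\tanh\psi}\mp\hat c\,(f_0+V_\pm f_1).
\]

The functions $f_i$, $V_\pm$ and $F_\pm$ depend only on the state $(\hat\ell,w_+,w_-)$. We write $\pa_{\hat\ell}$ and $\pa_\pm$ for the corresponding partial derivatives. Call a function of the state a \emph{symbol} if, as a function of $(\hat\ell,z)$, it is bounded together with all its derivatives for $\hat\ell$ sufficiently negative and $z$ in a fixed small ball. Since
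\[
\int_0^\phi\frac{c(\hat\ell+y)}{c(\hat\ell)}\,dy=\frac{z_+-z_-}2,
\]
\eqref{symb} shows that $\phi$ is a symbol. Hence so are
\[
f_0,\quad f_1/\hat c,\quad f_2,\quad f_3,\quad V_\pm/\hat c,\quad F_\pm/\hat c,\quad\hat c/(V_+-V_-).
\]
Up to terms quadratic in $z$,
\begin{gather*}
f_0=-3-3\hat c^2\phi,\qquad f_1=3\psi,\qquad f_2=1+\tfrac32(1+\hat\varpi)\phi,\qquad V_\pm=\pm\hat c(1+\hat b\phi)+(1-\hat c^2)\psi,\\
F_\pm=\big(\tfrac32(1+\hat\varpi)-1\big)\psi\mp\big(\tfrac32(1+\hat\varpi)+3\hat b-3\hat c^2\big)\hat c\,\phi.
\end{gather*}
In particular, at $z=0$ we have $F_\pm=f_1=0$ and
\begin{equation}\label{lin}
f_3=\tfrac12(1+3\hat\varpi),\qquad\pa_\pm F_\pm=-\tfrac12(\hat\beta_1+\hat\beta_2),\qquad\pa_\pm V_\pm=\tfrac12(1-\hat c^2+\hat b)\ge\tfrac13.
\end{equation}

\subsection{The Riccati equations}
\begin{lemma}\label{lem:ricc}
For each sign there are functions $\Theta,\Xi,\mc N,\mc R_0,\mc R_1$ of the state such that $Y_\pm=\Theta q_\pm+\Xi$ satisfies
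\begin{equation}\label{ricc}
L_\pm Y_\pm=-\mc N(Y_\pm-\Xi)^2+\mc R_1Y_\pm+\mc R_0.
\end{equation}
With $\Theta_0=\hat\HH/\hat A$, we have for small $z$
\[
\Theta=\Theta_0(1+O(|z|)),\qquad\mc N\sim\Theta_0^{-1},\qquad|\mc R_1|\lesa|z|,\qquad|\Xi|+|\mc R_0|\lesa\Theta_0|z|.
\]
\end{lemma}
\begin{proof}
We treat the upper sign; the other is symmetric. Commuting \eqref{riem} with $\eth$ gives
\[
L_+q_+=-(\pa_+V_+)q_+^2-(\pa_-V_+)q_+q_-+(f_3+\pa_+F_+-f_1\pa_{\hat\ell}V_+)q_++(\pa_-F_+)q_-+f_1\pa_{\hat\ell}F_+.
\]
For any function $\Phi$ of the state,
\[
L_+\Phi=\mathsf L\Phi+(V_+-V_-)q_-\pa_-\Phi,\qquad\mathsf L:=F_+\pa_++F_-\pa_-+(f_0+V_+f_1)\pa_{\hat\ell}.
\]
Define $\Theta$ and $\Xi$ by
\[
\pa_-\log\Theta=\frac{\pa_-V_+}{V_+-V_-},\qquad\pa_-\Xi=-\frac{\Theta\,\pa_-F_+}{V_+-V_-},\qquad(\Theta,\Xi)\big|_{w_-=0}=(\Theta_0,0).
\]
Since $\hat c\,\pa_-=\pa/\pa z_-$, the functions $\log(\Theta/\Theta_0)$ and $\Xi/\Theta_0$ are symbols which vanish at $z=0$. With this choice all terms containing $q_-$ cancel in $L_+Y_+$, and \eqref{ricc} holds with
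\begin{gather*}
\mc N=\pa_+V_+/\Theta,\qquad\mc R_1=f_3+\pa_+F_+-f_1\pa_{\hat\ell}V_++\mathsf L\log\Theta,\\
\mc R_0=\Theta f_1\pa_{\hat\ell}F_++\mathsf L\Xi-\mc R_1\Xi.
\end{gather*}
The operator $\mathsf L$ preserves the class of symbols which vanish at $z=0$. By \eqref{fried} and Lemma~\ref{lem:w}(a), $\mathsf L\log\Theta_0$ is a symbol whose value at $z=0$ is
\[
-3\pa_{\hat\ell}\log\Theta_0=-\tfrac12(1+3\hat\varpi)+\tfrac12(\hat\beta_1+\hat\beta_2).
\]
By \eqref{lin}, the symbols $\mc R_1$ and $\mc R_0/\Theta_0$ therefore vanish at $z=0$, and $\mc N\sim\Theta_0^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:shock}}
\emph{Step 1: a one-sided bound.} Assume that $|z|\le C_2\ve D$ on an interval starting at $T_0$. We will fix $C_2$ first, and then take $T_0$ large depending on $C_2$. Implicit constants in Steps 1 and 2 do not depend on $C_2$.

By Lemma~\ref{lem:w}, both $D$ and $\HH/c_*$ tend to zero and are integrable in $T$. Thus \eqref{areal} gives $|\hat\ell+3T|+|\lambda-T|\le1$. Consequently $\hat c\sim c_*$, $\Theta_0\sim\HH/A$ and $Ke^\lambda\sim\HH$. In particular $\Theta_0|z|\lesa C_2\ve\HH/c_*$. For $T_0$ large, Lemma~\ref{lem:ricc} and \eqref{data} now give
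\begin{equation}\label{small}
\ve\int\sup_x|\mc R_1|\,dT+\int\sup_x|\mc R_0|\,dT+\sup|\Xi|+\sup_x|Y_\pm(T_0)\mp\ve\cos(k_0x)|\le\frac\ve{100}.
\end{equation}
Drop the nonpositive term in \eqref{ricc} and integrate along the characteristics. We obtain
\begin{equation}\label{oneside}
Y_\pm\le2\ve\quad\text{everywhere},\qquad Y_+\le-\ve/2\quad\text{on }\mc C,
\end{equation}
where $\mc C$ is the integral curve of $L_+$ which starts at $k_0x=\pi$.

\emph{Step 2: the amplitude.} By \eqref{oneside}, $\pa_xw_\pm=Ke^\lambda q_\pm\le C\ve A$. By periodicity, the oscillation of $w_\pm$ on each slice is therefore $O(\ve A)$. At a maximum of $K$ on the slice we have $j=0$, and hence $w_++w_-=2\psi=0$. It remains to find a point at which $w_+-w_-$ is small.

Let $d\mathsf m=e^{\hat\ell+\lambda+2T}dx$, which is comparable to $dx$. Integrating over one period, set
\[
\mc I(T)=\int(e^\phi\cosh\psi-1)\,d\mathsf m=\int\big(\phi+O(|z|^2)\big)d\mathsf m.
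\]
The particle number $\int e^\phi\cosh\psi\,d\mathsf m$ is conserved, because $\bar\nabla_\mu(e^\ell u^\mu)=0$. Hence
\[
\frac{d\mc I}{dT}=-\int(f_0+f_2+2)\,d\mathsf m=-\frac32\mc I+O\Big(\sup_x\,(\hat\varpi+\hat c^2+|z|)|z|\Big).
\]
For $T_0$ large the error is at most $\ve D$. Also $|\mc I(T_0)|\lesa\ve D(T_0)$, and $d\log D/dT=\frac12(\beta_1-\beta_2)\ge-1$. Integrating gives $|\mc I|\lesa\ve D$. So each slice has a point where $|\phi|\lesa\ve D$, and there $|w_+-w_-|\lesa\ve A$.

We conclude that $|z|\le C_3\ve D$, with $C_3$ independent of $C_2$ and large enough to cover the data \eqref{data}. Take $C_2=2C_3$. By continuity, all the bounds above hold on $[T_0,T_+)$.

\emph{Step 3: the lifespan.} Suppose that $T_+<\infty$ and that $q_\pm$ are bounded. By \eqref{areal}, $\pa_x\hat\ell$ and $\pa_x\lambda$ are then bounded too. The evolution equations in \eqref{areal} and \eqref{riem} form a diagonal hyperbolic system for $(w_\pm,\hat\ell,\lambda)$, and our solution of it is bounded in $C^1$ with values in a compact set of states. By the continuation principle \cite{Maj} it is smooth up to $T_+$. Local existence for \eqref{EE} then extends it in areal coordinates beyond $T_+$, a contradiction. Thus $q_+$ or $q_-$ is unbounded whenever $T_+<\infty$.

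Let $y=-Y_\pm$ along a characteristic. Wherever $y\ge\ve/2$, \eqref{ricc} and \eqref{small} give
\[
\frac{dy}{dT}=\tilde{\mc N}y^2+\tilde{\mc R}y,\qquad\tilde{\mc N}\sim\frac A\HH,\qquad\int|\tilde{\mc R}|\,dT\le\frac1{50}.
\]
This is a linear equation for $1/y$. On $\mc C$ it holds for all $T<T_+$, and the positivity of $1/y$ forces $\ve\int_{T_0}^{T_+}A\HH^{-1}dT\lesa1$. Conversely, $y(T_0)\le2\ve$ on every characteristic, so $y\le4\ve$ for as long as $\ve\int_{T_0}^TA\HH^{-1}dT$ is below a fixed positive constant. By Lemma~\ref{lem:w}(d), this proves $T_+<\infty$ and \eqref{Tplus} in case (a), and $T_+=\infty$ in case (b).

\emph{Step 4: the breakdown is geometric.} Suppose in case (a) that $\bar\nabla_\mu u^\mu=\vartheta_1+2\vartheta_2$ and $\alpha$ were bounded. Then \eqref{kin} and \eqref{euler1d} would bound all first derivatives of $\ell$ and $\psi$, and hence $q_\pm$. This contradicts Step 3.

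Every point of the slab $T_0\le T<T_+$ lies within Lorentzian distance $d_0=(T_+-T_0)\sup K^{-1}<\infty$ of the initial slice. It is joined to that compact Cauchy surface by a maximising normal geodesic. If the maximal development were future timelike complete, the slab would lie in the image of $[0,d_0]\times\TT^3$ under the normal exponential map. That image is compact, so continuous scalars would be bounded on the slab. This proves (a).

\emph{Step 5: the lower bound.} In case (b), let $\sigma$ be the shear tensor of $u$, and consider the scalar
\[
\mc Q=(c\rho)^{-1/2}\big(|\sigma|+c^{-1}|\bar\nabla_uu|\big).
\]
We have $|\sigma|\sim|\vartheta_1-\vartheta_2|$. By \eqref{areal}--\eqref{riem},
\[
\vartheta_1-\vartheta_2-\alpha/c=u_\perp(w_+)+O(K|z|)=K\big((1+O(|z|))q_++O(|z|)\big).
\]
On $\mc C$, \eqref{oneside} gives $|q_+|\gtrsim\ve A/\HH\sim\ve c_*^{1/2}$, whereas $|z|\lesa\ve D=o(\ve A/\HH)$. Hence $\mc Q\gtrsim\ve$ on $\mc C$ at late times.

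For small $\ve$, the proof of Theorem~\ref{thm:main}(i) shows that Theorem~\ref{thm:stab} applies to the same solution. In the gauge \eqref{gauge} we have $(c\rho)^{1/2}\sim A/a$. The shear is conformally covariant, so it can be computed with the metric $a^{-2}\bar g$. By Lemma~\ref{lem:NX} and \eqref{euler},
\[
a|\sigma|\lesa|\pa v|+|\pa_\tau v|+a^{-1},\qquad\frac ac|\bar\nabla_uu|\lesa|\pa r|+c_*|v|\big(|\pa_\tau\varphi|+\HH\big).
\]
With \eqref{Mest} this gives $\mc Q\lesa A^{-1}\|U\|_{C^1}+o(1)$ on the slices of constant $\tau$. The curve $\mc C$ is timelike and future inextendible, so it meets every late slice. This proves (b). \qed

\appendix
\section{Asymptotics of the homogeneous solutions}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:w}]
Part (a) follows from \eqref{symb}, $\ell_*'=-3\HH$ and $h_*'=-3c_*^2\HH h_*$. The last identity also shows that $h_*$ is decreasing and that $h_*=a^{-o(1)}$. Since $h_*=a^3(\rho_*+p_*)$, we have
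\[
\HH^2\sim h_*/a,\qquad\HH\lesa\rho_*^{1/6},\qquad\HH\,d\tau=d\log a\sim-d\rho_*/\rho_*.
\]
In particular $\tau\to\infty$ as $a\to\infty$. By (A3), $\HH/c_*$ is integrable in $\log a$. Its logarithm is Lipschitz in $\log a$, so it tends to zero. Therefore $\HH\lesa c_*\le1$, which gives
\[
a^{-1/2}\lesa D=(c_*ah_*)^{-1/2}\lesa a^{-1/4}h_*^{-3/4},\qquad A\gtrsim a^{-3/4}.
\]
Together with $AD=(ah_*)^{-1}$, this proves (b). Since $(a\HH)^{-1}+D\lesa a^{-1/5}$, part (c) follows.

Finally, $A\,d\tau\sim c_*^{1/2}h_*^{-1}d\log a$. As $h_*$ is bounded, $\int^\infty A<\infty$ implies \eqref{crit}. Conversely, \eqref{crit} implies $\int^\infty c_*^2\,d\log a<\infty$. Then $h_*$ has a positive limit $h_\infty$, and $\int^\infty A<\infty$. In this case $a^3\rho_*\to h_\infty$, and integrating the Friedmann equation gives the remaining limits.
\end{proof}

\begin{lemma}[Anisotropic homogeneous solutions]\label{lem:bianchi}
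Assume \eqref{crit}. Every expanding translation-invariant solution on $\TT^3$ satisfies $S(\tau)\to0$, after a linear change of the spatial coordinates.
\end{lemma}
\begin{proof}
The momentum constraint gives $v=0$. Let $\tilde a=e^{-\ell/3}$, let $H=\frac13\tr_\gamma k$, and let $\sigma$ be the trace-free part of $k^i{}_j$. In proper time the equations give
\[
\frac{d\log\tilde a}{dt}=H,\qquad\frac d{dt}(\tilde a^3\sigma)=0,\qquad3H^2=\rho+\tfrac12|\sigma|^2.
\]
Hence $H$ stays positive, $\rho\sim\tilde a^{-3}$, $\tilde a\sim t^{2/3}$ and $|\sigma|=O(t^{-2})$, with constants depending on the solution. As $|\sigma|$ is integrable, $\tilde a^{-2}\gamma$ converges to a constant metric. We choose coordinates in which the limit is $\delta$. The time $\tau$ is defined by $\rho_*=3H^2$, so $\varphi=O(\tilde a^{-3})$ and $a/\tilde a\to1$. Thus $g\to\delta$, $a|\Sigma|=a^2|\sigma|\to0$ and $A^{-1}|U|=|\varphi|/D\to0$.
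\end{proof}

\end{document}
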